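\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linktocpage]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\mms}{\mathsf{X}}
\newcommand{\met}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\cost}{\mathsf{c}}
\newcommand{\rmd}{\mathrm{d}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\D}{\mathcal{D}}
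\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\MCP}{\mathrm{MCP}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\Hess}{Hess}
\allowdisplaybreaks

\begin{document}

\title[Nonbranching of geodesics]{Nonbranching of geodesics through variable Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that geodesics do not branch in
\begin{itemize}
\item $\CD(K,N)$ spaces with $N<\infty$ whose cotangent norms are uniformly convex and uniformly smooth,
\item Gromov--Hausdorff limits of reversible Finsler manifolds with such norms, provided the negative part of the weighted Ricci curvature has uniformly bounded integral along minimizing geodesics, and
\item infinitesimally Hilbertian spaces with negligible cut loci which obey a measure contraction property with a variable curvature bound.
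\end{itemize}
This takes Deng's nonbranching theorem beyond $\RCD$ spaces. All three results come from one inequality for the distances between four points. It implies that the endpoint of a geodesic is a H\"older continuous function of its midpoint once the initial point is fixed.

The proof uses neither Bochner's formula nor the heat flow. We also construct a compact $\RCD(K,\infty)$ space with branching geodesics, so the dimension bound cannot be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Outline}
A geodesic space is \emph{nonbranching} if two minimizing geodesics on $[0,1]$ which agree on an initial interval are equal. Lower sectional curvature bounds force this property. The synthetic Ricci curvature bounds $\CD(K,N)$ of Sturm \cite{sturm} and Lott--Villani \cite{lv} do not. For this reason nonbranching, or its ``essential'' version, is an extra assumption in the theorems on optimal maps \cite{cm-maps}, on needle decompositions and isoperimetry \cite{cm-iso}, and on globalization \cite{cmil}. The following is known about when it holds.
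\begin{itemize}
\item \textbf{Riemannian spaces.} Rajala--Sturm \cite{rs} showed that $\RCD(K,\infty)$ spaces are essentially nonbranching. Deng \cite{deng} proved that $\RCD(K,N)$ spaces with $N<\infty$ are nonbranching, which was new even for limits of Riemannian manifolds. His proof builds on Colding--Naber \cite{cn}. It rests on Hessian estimates obtained from Bochner's inequality and the linear heat flow.
\item \textbf{Counterexamples.} The normed space $\ell^\infty_n$ satisfies $\CD(0,n)$ and branches \cite{villani}. The more elaborate examples of Ketterer--Rajala \cite{kr} and Magnabosco \cite{magnabosco} are modeled on the same norm. Geodesics can also branch in sub-Riemannian manifolds, by Mietton--Rizzi \cite{mr}.
\end{itemize}
This leaves the question we answer here. \emph{Does a finite-dimensional lower Ricci curvature bound exclude branching as soon as the infinitesimal norms are uniformly convex and uniformly smooth?} We have two situations in mind, and the tools of \cite{cn,deng} are missing in both.
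\begin{itemize}
\item \textbf{Finsler spaces.} The heat flow is nonlinear and does not contract Wasserstein distances \cite{os}. To our knowledge, even essential nonbranching has been open for limits of Finsler manifolds with the usual uniform bounds.
\item \textbf{Measure contraction.} The property $\MCP(K,N)$ \cite{ohta-mcp,sturm} is weaker than $\CD(K,N)$. It holds on the Heisenberg groups, which satisfy no $\CD$ condition \cite{juillet}. We know of no earlier result that derives nonbranching from it for infinitesimally Hilbertian spaces.
\end{itemize}

Our variable curvature hypotheses follow the work of Braun--McCann \cite{bm} on variable timelike Ricci curvature bounds, which extends ideas of Ketterer \cite{ketterer}. There, curvature enters as the potential of an ODE along individual rays, so that it may be controlled by integrals along geodesics instead of pointwise. Estimates are then localized to the rays of a single function, and a segment inequality converts integrals along rays into integrals over a tube. In \cite{bm}, this localization presupposes essential nonbranching. Our argument, in positive signature, also uses a segment inequality, and it \emph{proves} nonbranching.

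\subsection*{Results}

\subsubsection*{Nonbranching}
Let $(\mms,\met,\meas)$ be a metric measure space, and let $|\rmd f|$ denote the minimal weak upper gradient of $f$. Given $\Lambda\geq1$, we call $\mms$ \emph{$\Lambda$-quasi-Hilbertian} if all locally Lipschitz functions $f$ and $g$ satisfy
\begin{align}\label{Eq:QH}
\frac{2}{\Lambda}\,|\rmd f|^2\leq|\rmd(g+f)|^2+|\rmd(g-f)|^2-2\,|\rmd g|^2\leq2\Lambda\,|\rmd f|^2\quad\meas\textnormal{-a.e.}
\end{align}
The case $\Lambda=1$ is infinitesimal Hilbertianity \cite{gigli15}. On a reversible Finsler manifold, \eqref{Eq:QH} says that the uniform convexity and smoothness constants are at most $\Lambda$. We say $\mms$ has \emph{negligible cut loci} if for every $y\in\mms$, $\meas$-a.e.~point is joined to $y$ by exactly one geodesic.

\begin{theorem}[Nonbranching]\label{Th:A}
Let $\mms$ be $\Lambda$-quasi-Hilbertian, and let $1<N<\infty$. Assume one of the following.
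\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\mms$ satisfies $\CD(K,N)$ for some $K\in\R$.
\item $\mms$ has negligible cut loci and satisfies $\MCP(k,N)$ for a continuous function $k\colon\mms\to\R$, cf.~Definition \ref{Def:MCP}.
\end{enumerate}
Then $\mms$ is nonbranching.
\end{theorem}

The case $\Lambda=1$ of (i) is Deng's theorem, of which we get a new and short proof. For $\Lambda>1$, no form of nonbranching is assumed in (i). Part (ii) covers essentially nonbranching $\MCP(K,N)$ spaces, since these have negligible cut loci by \cite{cm-maps}.

The next theorem needs no pointwise curvature bound.

\begin{theorem}[Limits under integral bounds along geodesics]\label{Th:B}
Let $(M_j,o_j)_{j}$ be pointed, complete, connected, reversible Finsler manifolds with smooth measures. Assume they satisfy \eqref{Eq:QH} with a common $\Lambda$, and that their dimensions are at most $N$, where $1<N<\infty$. Suppose for every $R>0$,
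\begin{align}\label{Eq:Worldline}
\sup_j\,\sup_\gamma\int\Ric_N(\dot\gamma_r)_-\d r<\infty,
\end{align}
where $\gamma$ ranges over the minimizing unit speed geodesics in the ball of radius $R$ about $o_j$. Then every pointed Gromov--Hausdorff limit of $(M_j,o_j)_j$ is nonbranching.
\end{theorem}

Condition \eqref{Eq:Worldline} is the counterpart of the ``worldline bounds'' considered in \cite{bm}. It holds if $\Ric_N\geq K$ uniformly, but is strictly weaker. Thus Theorem \ref{Th:B} goes beyond \cite{deng} even for Riemannian manifolds.

\subsubsection*{A quantitative estimate}
Both theorems follow from the next one. The notion of a \emph{contracting} ball in it is given in Definition \ref{Def:Contracting}. All spaces in Theorem \ref{Th:A} and all manifolds in Theorem \ref{Th:B} are locally contracting, cf.~Proposition \ref{Pr:Contracting}.

\begin{theorem}[Four-point inequality]\label{Th:C}
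Let $\mms$ be $\Lambda$-quasi-Hilbertian and locally contracting. Assume the closed ball of radius $4R$ about $x\in\mms$ is $(n,A)$-contracting. Then there are constants $C,\kappa>0$ depending only on $n$, $A$, and $\Lambda$ such that for all $z_1,z_2\in\mms$ within distance $R$ of $x$, every $q\in\mms$, and every $0<s<1$,
\begin{align}\label{Eq:Main}
\sum_{i=1}^2\Big[\frac{\met(x,q)^2}{s}+\frac{\met(q,z_i)^2}{1-s}-\met(x,z_i)^2\Big]\geq\frac{R^2}{C}\,\Big[\frac{s\,\met(z_1,z_2)^2}{R^2}\Big]^{\kappa}.
\end{align}
\end{theorem}

Each bracket on the left is nonnegative. It vanishes exactly when $q$ is an $s$-intermediate point of $x$ and $z_i$. Since \eqref{Eq:Main} only involves distances, it survives Gromov--Hausdorff limits. It also gives a H\"older estimate for the prolongation of geodesics (Corollary \ref{Cor:Holder}), which we have not found in the literature even for Riemannian manifolds with $\Ric\geq0$.

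\subsubsection*{Sharpness and scope}
The bound on $\Lambda$ is necessary, because $\ell_n^\infty$ is a limit of smooth normed spaces. In Section \ref{Sec:Examples} we show the following.
\begin{itemize}
\item No $L^p$-bound on the curvature with $p<\infty$ can replace \eqref{Eq:Worldline}.
\item Geodesics can branch in a compact $\RCD(K,\infty)$ space.
\end{itemize}
We do not know if negligibility of the cut loci can be removed from Theorem \ref{Th:A}(ii). We make no claim about the Lorentzian analog of our question, for which see \cite{bsc}. The Lorentzian Lagrangian degenerates at the light cone, so there is no counterpart of the constant $\Lambda$.

\subsection*{Motivation of Proposition \ref{Pr:Step}}
This paragraph is only a guide to the proof. Let $e_t\geq0$ be half of one bracket in \eqref{Eq:Main}, as a function of $q$ at time $s=t$. On a Riemannian manifold, $e$ grows at the rate $|\nabla e|^2/2$ along any geodesic from $x$, and $\Delta e$ is bounded from above. In dimension one, $e\geq0$ and $e''\leq C$ give $|\nabla e|^2\leq2Ce$. Then Gronwall's lemma prevents $e$ from leaving zero, which is nonbranching.

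In higher dimensions, this gradient bound only holds on average. Averages over balls go back to Abresch--Gromoll \cite{ag} and Colding--Naber \cite{cn}, and it is the transport of balls along geodesics which calls for Hessian estimates. We average over \emph{tubes} instead, that is, over sublevel sets of a second excess function. Tubes are carried into themselves by the rays from $x$, so measure contraction controls them directly. We run the iteration of De Giorgi \cite{degiorgi} and the logarithmic estimate of Moser \cite{moser} on tubes, with a segment inequality in place of the Sobolev and Poincar\'e inequalities.

\subsection*{Organization}
Section \ref{Sec:MMS} sets up the first-order calculus and turns variable curvature bounds into a contraction property. Section \ref{Sec:Excess} contains the energy estimate and the segment inequality for excess functions. In Section \ref{Sec:Growth} we prove Theorem \ref{Th:C}. Section \ref{Sec:Applications} derives Theorems \ref{Th:A} and \ref{Th:B}, and Section \ref{Sec:Examples} gives the examples.

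\section{Metric measure spaces}\label{Sec:MMS}

\subsection{Basic notions}
Throughout, $(\mms,\met)$ is a proper geodesic space and $\meas$ is a Radon measure with full support. \emph{Geodesics} are minimizing, have constant speed, and are defined on compact intervals. A \emph{random geodesic} $\sigma$ is a Borel probability measure on the geodesics with a given domain, and $\E$ denotes its expectation. We call $\sigma$ \emph{bounded} if it lives in a bounded set and there is a constant $\rho$ with $\law(\sigma_t)\leq\rho\,\meas$ for all $t$.

\subsection{First-order calculus}
We use the differential $\rmd f$ of a locally Lipschitz function $f$, whose pointwise norm $|\rmd f|$ is the minimal weak upper gradient. We need the following facts from \cite{ags1,gigli15,gigli18}.
\begin{itemize}
\item The differential is linear and obeys the chain and Leibniz rules. It vanishes $\meas$-a.e.~on each level set of $f$. Its norm is at most the local Lipschitz constant of $f$.
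\item Given $f_1,\dots,f_m$, for $\meas$-a.e.~$p$ the map $a\mapsto|\sum a_i\,\rmd f_i|(p)$ on $\Q^m$ extends to a seminorm $\|\cdot\|_p$ on $\R^m$. It also computes the norm of $\sum a_i\,\rmd f_i$ if the coefficients $a_i$ are functions.
\item If $\sigma$ is a bounded random geodesic, then almost surely, for a.e.~$t$ and all $a\in\R^m$,
\begin{align}\label{Eq:Upper}
\Big|\sum_{i=1}^m a_i\,(f_i\circ\sigma)'(t)\Big|\leq\|a\|_{\sigma_t}\,|\dot\sigma|.
\end{align}
\end{itemize}
For rational $a$, \eqref{Eq:Upper} is the upper gradient property along test plans. The general case follows by density.

\begin{lemma}[Pairing of differentials and gradients]\label{Le:Pairing}
Let $\mms$ be $\Lambda$-quasi-Hilbertian. Then the limit
\begin{align*}
\rmd f(\nabla g):=\lim_{\alpha\to0}\frac{|\rmd g+\alpha\,\rmd f|^2-|\rmd g|^2}{2\alpha}
\end{align*}
exists $\meas$-a.e. It is linear in $\rmd f$, and $\rmd f(\nabla(\alpha g))=\alpha\,\rmd f(\nabla g)$ for $\alpha\in\R$. Moreover,
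\begin{gather}
\frac{|\rmd f|^2}{2\Lambda}\leq\frac{|\rmd(g+f)|^2}{2}-\frac{|\rmd g|^2}{2}-\rmd f(\nabla g)\leq\frac{\Lambda\,|\rmd f|^2}{2},\label{Eq:Taylor}\\
\rmd f(\nabla(g+f))-\rmd f(\nabla g)\geq\Lambda^{-1}\,|\rmd f|^2,\label{Eq:Monotone}\\
|\rmd h(\nabla(g+f))-\rmd h(\nabla g)|\leq\Lambda\,|\rmd h|\,|\rmd f|.\label{Eq:Lipschitz}
\end{gather}
At $\meas$-a.e.~point, these hold simultaneously for all linear combinations of finitely many given functions.
\end{lemma}

\begin{proof}
By \eqref{Eq:QH}, for $\meas$-a.e.~$p$ the function $F:=\|\cdot\|_p^2/2$ on $\R^m$ obeys
\begin{align*}
\Lambda^{-1}\|b\|_p^2\leq F(a+b)+F(a-b)-2F(a)\leq\Lambda\,\|b\|_p^2 .
\end{align*}
So the Hessian $H$ of any mollification of $F$ satisfies $\Lambda^{-1}\|b\|_p^2\leq H(b,b)\leq\Lambda\|b\|_p^2$. By Cauchy--Schwarz, $|H(b,b')|\leq\Lambda\|b\|_p\|b'\|_p$. It follows that $F$ is of class $C^1$. The three inequalities are obtained by integrating $H$ along segments and removing the mollification. Homogeneity follows from $F(\alpha a)=\alpha^2F(a)$.
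\end{proof}

\subsection{Variable curvature bounds and contraction}

\begin{definition}[Contracting balls]\label{Def:Contracting}
Let $n,A\geq1$. A closed ball $B\subset\mms$ is \emph{$(n,A)$-contracting} if \textnormal{a.} holds together with at least one of \textnormal{b.} and \textnormal{c.}
\begin{enumerate}[label=\textnormal{\alph*.}]
\item \textnormal{\textbf{Contraction.}} For every $y\in B$ and every Borel set $P\subset B$ with $\meas[P]>0$, there is a random geodesic $\sigma$ on $[0,1]$ such that $\sigma_0$ is uniformly distributed on $P$, $\sigma_1=y$, and for every $0\leq t<1$,
\begin{align}\label{Eq:Contraction}
\law(\sigma_t)\leq(1-t)^{-n}\,\meas[P]^{-1}\,\meas.
\end{align}
\item \textnormal{\textbf{Uniqueness.}} For every $y\in B$, $\meas$-a.e.~point of $B$ is joined to $y$ by exactly one geodesic.
\item \textnormal{\textbf{Bounded interpolation.}} Let $\mu_0,\mu_1\leq\rho\,\meas$ be probability measures on the concentric ball of twice the radius. Then there is a random geodesic $\sigma$ on $[0,1]$ whose endpoints form a $W_2$-optimal coupling of $\mu_0$ and $\mu_1$, with $\law(\sigma_t)\leq A\rho\,\meas$ for all $t$.
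\end{enumerate}
We call $\mms$ \emph{locally contracting} if each closed ball is $(n,A)$-contracting for some $n$ and $A$.
\end{definition}

The next definition is the analog in positive signature of the variable measure contraction property of \cite[App.~A]{bm}, written with the distortion coefficients of \cite{ketterer}. For constant $k$ it is Ohta's condition \cite{ohta-mcp}.

\begin{definition}[Variable measure contraction]\label{Def:MCP}
Let $k\colon\mms\to\R$ be continuous and $N>1$. For a geodesic $\gamma$ on $[0,1]$ of length $\theta>0$, let $j$ solve
\begin{align*}
(N-1)\,j''(r)+k(\gamma_{r/\theta})\,j(r)=0,\qquad j(0)=0,\quad j'(0)=1.
\end{align*}
Set $\varsigma_\gamma(t):=t\,[j(t\theta)/j(\theta)]^{N-1}$ if $j>0$ on $(0,\theta]$, and $\varsigma_\gamma(t):=\infty$ otherwise. For constant $\gamma$, set $\varsigma_\gamma(t):=t^N$.

We say $\mms$ satisfies $\MCP(k,N)$ if for every $y\in\mms$ and every bounded Borel set $P$ with $\meas[P]>0$, there is a random geodesic $\gamma$ from $y$ to a uniformly distributed point of $P$ such that $\E[\varsigma_\gamma(t)\,1_S(\gamma_t)]\leq\meas[S]/\meas[P]$ for all Borel sets $S$ and all $0<t<1$.
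\end{definition}

Curvature is used only through the following form of the classical Riccati comparison.

\begin{lemma}[Comparison along a ray]\label{Le:Ray}
Let $j>0$ be of class $C^2$ on $(0,\theta]$ with $(N-1)\,j''+k\,j\leq0$, and let $I:=\int_0^\theta k_-\d r$. Then for $0<t\leq1$,
\begin{align*}
t\,\Big[\frac{j(t\theta)}{j(\theta)}\Big]^{N-1}\geq t^{N+\theta I}.
\end{align*}
\end{lemma}

\begin{proof}
The function $\psi:=(N-1)\,j'/j$ obeys $\psi'\leq k_--\psi^2/(N-1)$. Set $\chi(r):=\psi(r)-\int_0^rk_-$. Wherever $\chi>0$, we have $\chi'\leq-\chi^2/(N-1)$. If $\chi(r_0)>(N-1)/r_0$, then $\chi$ would blow up in $(0,r_0)$. Hence $\psi(r)\leq(N-1)/r+I$. Integrate this over $[t\theta,\theta]$ and use $1-t\leq-\log t$.
\end{proof}

\begin{proposition}[Curvature bounds imply contraction]\label{Pr:Contracting}
The spaces in Theorem \ref{Th:A} are locally contracting. So is every complete, connected, reversible Finsler manifold with a smooth measure and dimension at most $N$. On such a manifold, a ball of radius $R$ is $(N+2RI,1)$-contracting if $I$ bounds the integral of $(\Ric_N)_-$ along all geodesics with endpoints in it.
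\end{proposition}

\begin{proof}
Under $\MCP(k,N)$, property a.~follows from Lemma \ref{Le:Ray} by reversing the geodesics, since $k$ is bounded on bounded sets. Negligible cut loci give b.

For $\CD(K,N)$ spaces we use two theorems of Rajala \cite{rajala}. First, $\CD(K,N)$ implies $\MCP(K,N)$, which gives a. Second, probability measures $\mu_0,\mu_1\leq\rho\,\meas$ with bounded supports are joined by a $W_2$-geodesic with $\mu_t\leq A\rho\,\meas$. Here $A$ depends only on $K$, $N$, and the diameter of the union of the supports. This gives c.

On a Finsler manifold, the cut locus of a point $y$ is negligible. Write $\meas$ in polar coordinates about $y$ as $j^{N-1}\d r\d\omega$. Before the cut locus, Bishop's inequality states $(N-1)\,j''+\Ric_N(\dot\gamma)\,j\leq0$ along each ray $\gamma$, see \cite{ohta-book}. The map that multiplies $r$ by $t$ is injective off the cut locus, with Jacobian $t\,[j(tr)/j(r)]^{N-1}$. Now apply Lemma \ref{Le:Ray}.
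\end{proof}

\begin{hypothesis}[Standing assumption]\label{Ass}
Until the end of Section \ref{Sec:Growth}, $\mms$ is $\Lambda$-quasi-Hilbertian and locally contracting, and $B$ is an $(n,A)$-contracting ball. The letter $C$ denotes constants which depend only on $n$, $A$, and $\Lambda$.
\end{hypothesis}

\subsection{Laplacian comparison}
The next lemma and its proof are due to Gigli \cite{gigli15}. We repeat the argument to show it needs nothing beyond \eqref{Eq:Contraction}.

\begin{lemma}[Laplacian comparison]\label{Le:Laplace}
Let $y\in B$ and $h:=\met(\cdot,y)^2/2$. Then $|\rmd h|=\met(\cdot,y)$ $\meas$-a.e. Every Lipschitz function $\varphi\geq0$ supported in $B$ satisfies
\begin{align*}
-\int\rmd\varphi(\nabla h)\d\meas\leq n\int\varphi\d\meas.
\end{align*}
\end{lemma}

\begin{proof}
Take $\sigma$ from \eqref{Eq:Contraction} with $P=B$. It is bounded on $[0,1/2]$, and $|\dot\sigma|=\met(\sigma_0,y)$. Let $\alpha\geq0$ and $g:=h+\alpha\varphi$. By \eqref{Eq:Upper},
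\begin{align*}
\Big[t-\frac{t^2}{2}\Big]\,\E|\dot\sigma|^2+\alpha\,\E[\varphi(\sigma_0)-\varphi(\sigma_t)]\leq\frac12\,\E\int_0^t\big[|\rmd g|^2(\sigma_r)+|\dot\sigma|^2\big]\d r.
\end{align*}
By \eqref{Eq:Contraction}, $\E\varphi(\sigma_t)\leq(1-t)^{-n}\,\E\varphi(\sigma_0)$. The densities of $\sigma_r$ are bounded, so they converge weakly-$*$ in $L^\infty$ to that of $\sigma_0$ as $r\to0$. Dividing by $t$ and letting $t\to0$ gives
\begin{align*}
\frac12\int_B\met(\cdot,y)^2\d\meas-\alpha n\int\varphi\d\meas\leq\frac12\int_B|\rmd g|^2\d\meas.
\end{align*}
Since $|\rmd h|\leq\met(\cdot,y)$, the choice $\alpha=0$ forces equality $\meas$-a.e.~on $B$. The same argument applies on all larger balls. Finally, expand $|\rmd g|^2$ by \eqref{Eq:Taylor}, divide by $\alpha$, and let $\alpha\to0$.
\end{proof}

\section{Excess functions}\label{Sec:Excess}

\subsection{The cost relative to a base point}
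Fix $x\in B$. For $t>0$, set $u_t:=\met(x,\cdot)^2/2t$. By Lemma \ref{Le:Laplace},
\begin{align}\label{Eq:HJ}
\partial_tu+\tfrac12\,|\rmd u|^2=0\quad\meas\textnormal{-a.e.}
\end{align}
For $0<s<t$ and $p,q\in\mms$, define the \emph{cost}
\begin{align*}
\cost(s,p;t,q):=u_s(p)+\frac{\met(p,q)^2}{2(t-s)}-u_t(q).
\end{align*}
For a geodesic $\sigma$ on $[s,t]$, we write $\cost(\sigma):=\cost(s,\sigma_s;t,\sigma_t)$. The triangle inequality and $(a+b)^2/(s+t)\leq a^2/s+b^2/t$ give the following.
\begin{itemize}
\item The cost is nonnegative. It vanishes along geodesics that start from $x$ at time $0$.
\item For $s<t<r$, we have $\cost(s,p;r,y)\leq\cost(s,p;t,q)+\cost(t,q;r,y)$. Equality holds if the three points lie on one geodesic at the times $s$, $t$, and $r$.
\end{itemize}

The \emph{excess function with tip $(b,y)$} is
\begin{align*}
e_t(p):=\cost(t,p;b,y),\qquad0<t<b.
\end{align*}
We refer to its sublevel sets as \emph{tubes}. By the above, $e_t(\sigma_t)$ is nondecreasing in $t$ along every geodesic $\sigma$ with $\sigma_0=x$. We denote the derivative along these rays by
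\begin{align*}
\D f:=\partial_tf+\rmd f(\nabla u).
\end{align*}

\begin{lemma}[Differential inequalities]\label{Le:Excess}
Let $e$ be the excess function with tip $(b,y)$, where $y\in B$. Define $Z\varphi:=\rmd\varphi(\nabla u)-\rmd\varphi(\nabla(u-e))$, which is linear in $\rmd\varphi$. Then $\meas$-a.e.,
\begin{gather}
(2\Lambda)^{-1}\,|\rmd e|^2\leq\D e\leq\tfrac12\,\Lambda\,|\rmd e|^2,\label{Eq:De}\\
Ze\geq\Lambda^{-1}\,|\rmd e|^2,\qquad|Z\varphi|\leq\Lambda\,|\rmd\varphi|\,|\rmd e|.\label{Eq:Z}
\end{gather}
For $0<t<b$ and every Lipschitz function $\varphi\geq0$ supported in $B$,
\begin{align}\label{Eq:Elliptic}
-\int Z\varphi\d\meas\leq\Big[\frac nt+\frac n{b-t}\Big]\int\varphi\d\meas.
\end{align}
\end{lemma}

\begin{proof}
Let $v_t:=\met(\cdot,y)^2/2(b-t)$. Then $\rmd v=-\rmd(u-e)$, and $\partial_tv=|\rmd v|^2/2$ by Lemma \ref{Le:Laplace}. With \eqref{Eq:HJ}, we get
\begin{align*}
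\D e=\tfrac12\,|\rmd(u-e)|^2-\tfrac12\,|\rmd u|^2+\rmd e(\nabla u).
\end{align*}
So \eqref{Eq:De} is \eqref{Eq:Taylor}. The inequalities \eqref{Eq:Z} are \eqref{Eq:Monotone} and \eqref{Eq:Lipschitz}. Since $Z\varphi=\rmd\varphi(\nabla u)+\rmd\varphi(\nabla v)$, Lemma \ref{Le:Laplace} gives \eqref{Eq:Elliptic}.
\end{proof}

\subsection{Energy of tubes}
We will combine an excess function whose tip is near with a large multiple of one whose tip is far away. The second has almost nonpositive Laplacian, which compensates for the large factor.

\begin{definition}[Admissible functions]
Let $J=[s_0,s_1]$ with $1\leq s_0<s_1\leq s_0+2$. Let $w$ and $e$ be excess functions with tips $(b,y)$ and $(T,z)$, where $y,z\in B$ and $b,T>s_1$. We call $f:=w+Me$ \emph{admissible on $J$} if either $M=0$, or $M\geq1$ and
\begin{align}\label{Eq:Small}
M\,\Big[\frac nt+\frac n{T-t}\Big]\leq1\quad\textnormal{for all }t\in J.
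\end{align}
In either case, we set $\Theta:=|\rmd w|^2+M^2\,|\rmd e|^2$.
\end{definition}

From \eqref{Eq:De} we obtain
\begin{align}\label{Eq:Theta}
|\rmd f|^2\leq2\Theta,\qquad(2\Lambda)^{-1}\,|\rmd w|^2\leq\D f\leq\tfrac12\,\Lambda\,\Theta.
\end{align}
It is essential that no constant $C$ below depends on $M$.

\begin{lemma}[Volume and energy]\label{Le:Energy}
Let $f$ be admissible on $J$. Let $\lambda>0$ satisfy $\{f_t<\lambda\}\subset B$ for all $t\in J$. Then for $s\leq t$ in $J$,
\begin{gather}
\meas[f_t<\lambda]\leq3^n\,\meas[f_s<\lambda],\label{Eq:Volume}\\
\int_s^{s_1}\!\!\int_{\{f_r<\lambda\}}\Theta\d\meas\d r\leq C\lambda\,\meas[f_s<\lambda].\label{Eq:Energy}
\end{gather}
\end{lemma}

\begin{proof}
Contract $\{f_t<\lambda\}$ towards $x$ by the factor $s/t\geq1/3$. The contracted points lie in $\{f_s<\lambda\}$, since $f$ is nondecreasing along the rays from $x$. Thus \eqref{Eq:Volume} follows from \eqref{Eq:Contraction}.

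Let $\varphi_t:=(\lambda-f_t)_+$ and $\Phi(t):=\int\varphi_t\d\meas$. By \eqref{Eq:Volume}, $\Phi(t)\leq3^n\lambda\,\meas[f_s<\lambda]$ for $t\geq s$. The function $\Phi$ is Lipschitz. By Lemma \ref{Le:Laplace} and \eqref{Eq:Theta}, for a.e.~$t$,
\begin{align*}
\Phi'(t)=-\int_{\{f_t<\lambda\}}\D f\d\meas-\int\rmd\varphi_t(\nabla u_t)\d\meas\leq-\frac1{2\Lambda}\int_{\{f_t<\lambda\}}|\rmd w|^2\d\meas+n\,\Phi(t).
\end{align*}
Integrating in time gives \eqref{Eq:Energy} with $|\rmd w|^2$ in place of $\Theta$.

If $M\geq1$, let $Z$ be the operator associated with $e$. By \eqref{Eq:Z} and Young's inequality,
\begin{align*}
M\,Zf\geq\frac{M^2\,|\rmd e|^2}{\Lambda}-\Lambda M\,|\rmd w|\,|\rmd e|\geq\frac{M^2\,|\rmd e|^2}{2\Lambda}-\frac{\Lambda^3\,|\rmd w|^2}{2}.
\end{align*}
On the other hand, \eqref{Eq:Elliptic} for $\varphi_t$ and \eqref{Eq:Small} give $\int_{\{f_t<\lambda\}}M\,Zf\d\meas\leq\Phi(t)$. Hence
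\begin{align*}
\int_{\{f_t<\lambda\}}M^2\,|\rmd e|^2\d\meas\leq\Lambda^4\int_{\{f_t<\lambda\}}|\rmd w|^2\d\meas+2\Lambda\,\Phi(t).
\end{align*}
Another integration in time proves \eqref{Eq:Energy}.
\end{proof}

\subsection{A segment inequality}
The following is a relative of the segment inequality of Cheeger--Colding \cite{cc}, and of its versions in \cite{bm,vr}. The length of the geodesics does not appear in it. It is replaced by their cost, which measures how far they deviate from the rays from $x$.

\begin{lemma}[Segment inequality]\label{Le:Segment}
Let $f$ be a linear combination of excess functions defined on $[s,t]$. Let $\phi\colon\R\to\R$ be Lipschitz and piecewise $C^1$, with $\phi':=0$ at its corners. Then every bounded random geodesic $\sigma$ on $[s,t]$ and every $\alpha>0$ satisfy
\begin{align*}
&\E\big[\phi(f_t(\sigma_t))-\phi(f_s(\sigma_s))\big]\\
&\qquad\leq\frac{\E\,\cost(\sigma)}{\alpha}+\E\int_s^t\Big[\phi'(f)\,\D f+\frac{\Lambda\alpha}{2}\,\phi'(f)^2\,|\rmd f|^2\Big](r,\sigma_r)\d r.
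\end{align*}
\end{lemma}

\begin{proof}
Up to functions of time alone, $u$ and $f$ are linear combinations of finitely many squared distance functions, with coefficients that are smooth in time. Let a prime on $u$ or $f$ denote the total derivative along $r\mapsto(r,\sigma_r)$, and set $\beta:=\alpha\,\phi'(f_r(\sigma_r))$. By \eqref{Eq:Upper}, \eqref{Eq:Taylor}, and \eqref{Eq:HJ}, almost surely and for a.e.~$r$,
\begin{align*}
u'+\beta f'&\leq\partial_tu+\beta\,\partial_tf+\tfrac12\,|\rmd u+\beta\,\rmd f|^2+\tfrac12\,|\dot\sigma|^2\\
&\leq\beta\,\D f+\tfrac12\,\Lambda\beta^2\,|\rmd f|^2+\tfrac12\,|\dot\sigma|^2.
\end{align*}
The integral of $|\dot\sigma|^2/2-u'$ over $[s,t]$ is $\cost(\sigma)$. The integral of $\beta f'$ is $\alpha$ times the increment of $\phi(f)$.
\end{proof}

We apply this to geodesics which start in a small set and spread out quickly. This is the only place where b.~or c.~in Definition \ref{Def:Contracting} is used.

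\begin{lemma}[Spreading geodesics]\label{Le:Spread}
Let $P,Y\subset B$ be Borel sets and $0<\theta\leq1/2$, with $0<\meas[P]\leq\theta^n\,\meas[Y]$. Let $0<s<r$ and $\ell:=\theta\,(r-s)$. Then there is a bounded random geodesic $\sigma$ on $[s,s+\ell]$ with $\sigma_s\in P$ almost surely, such that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\law(\sigma_t)\leq C\,\meas[P]^{-1}\,\meas$ for all $t$,
\item $\law(\sigma_{s+\ell})\leq\theta^{-n}\,\meas[Y]^{-1}\,\meas$, and
\item $\E\,\cost(\sigma)\leq\sup\{\cost(s,p;r,q):p\in P,\,q\in Y\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in P$, contract $Y$ towards $p$ as in \eqref{Eq:Contraction}, and reverse the geodesics. The random geodesics with the required properties form a compact set, whose graph in $p$ is closed. So the choice can be made measurably. Let $p$ be uniformly distributed on $P$. We obtain a random geodesic $\tau$ on $[s,r]$ whose endpoints are independent and uniformly distributed on $P$ and $Y$. Its restriction to $[s,s+\ell]$ satisfies (ii) by \eqref{Eq:Contraction}. It satisfies (iii) because the cost is nonnegative and additive along geodesics.

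Assume b. For a.e.~$q\in Y$, uniqueness shows that $\tau$ conditioned on $\tau_r=q$ is the contraction of $P$ towards $q$. Thus (i) holds with the constant $2^n$, and we let $\sigma$ be the restriction of $\tau$.

Assume c. The laws of $\tau_s$ and $\tau_{s+\ell}$ are both at most $\meas[P]^{-1}\,\meas$. Let $\sigma$ be the random geodesic between them given by c., parametrized on $[s,s+\ell]$. Then (i) and (ii) hold. Optimality gives $\E\,\met(\sigma_s,\sigma_{s+\ell})^2\leq\E\,\met(\tau_s,\tau_{s+\ell})^2$. The other terms of the expected cost depend only on the two marginals, so (iii) holds too.
\end{proof}

\section{Growth of the excess}\label{Sec:Growth}

\subsection{Volume of tubes}
We now show that a nonempty tube is, up to a constant, at least as large as any set that can be reached from it at comparable cost.

\begin{proposition}[De Giorgi lemma for tubes]\label{Pr:DeGiorgi}
Let $f$ be admissible on $J=[t_0-1,t_0]$. Let $\eta>0$ and $t_0+1\leq r\leq t_0+4$, and let $Y\subset B$ be Borel. Assume
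\begin{enumerate}[label=\textnormal{\alph*.}]
\item $\{f_t<2\eta\}\subset B$ for all $t\in J$,
\item $\cost(t,p;r,q)\leq10\eta$ whenever $t\in J$, $f_t(p)<2\eta$, and $q\in Y$, and
\item $\{f_{t_0}<\eta\}$ is nonempty.
\end{enumerate}
Then $\meas[Y]\leq C\,\meas[f_{t_0-1}<2\eta]$.
\end{proposition}

\begin{proof}
We may assume $\meas[Y]>0$. For integers $j\geq0$, set
\begin{align*}
t_j':=t_0-2^{-j},\qquad\lambda_j:=(1+2^{-j})\,\eta,\qquad V_j:=\meas[f_{t'_j}<\lambda_j],\qquad a_j:=V_j/\meas[Y].
\end{align*}
The set in c.~is open and $\meas$ has full support. Hence by \eqref{Eq:Volume},
\begin{align}\label{Eq:Positive}
\inf_jV_j\geq3^{-n}\,\meas[f_{t_0}<\eta]>0.
\end{align}
We claim
\begin{align}\label{Eq:Recursion}
a_{j+1}\leq C\,8^j\,a_j^{1+1/n}.
\end{align}
Suppose this holds and $a_0\leq C^{-n}\,8^{-n^2}$. Then induction gives $a_j\leq8^{-nj}a_0$, which contradicts \eqref{Eq:Positive}. So the proposition follows from \eqref{Eq:Recursion}.

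Fix $j$, and abbreviate
\begin{align*}
h:=2^{-j-1}=t'_{j+1}-t'_j,\qquad\ell:=5\,(2\cdot3^n\,a_j)^{1/n}.
\end{align*}
Note that $\lambda_j-\lambda_{j+1}=h\eta$. If $\ell>h$, then $V_{j+1}\leq3^nV_j\leq3^n(\ell/h)\,V_j$ by \eqref{Eq:Volume}, which implies \eqref{Eq:Recursion}. So assume $\ell\leq h$.

Let $t'_j\leq s\leq t'_{j+1}$. Then $s+\ell\leq t_0$ and $1\leq r-s\leq5$. Set $P:=\{f_s<\lambda_{j+1}\}$ and $\theta:=\ell/(r-s)\leq1/2$. By \eqref{Eq:Volume} and the choice of $\ell$,
\begin{align*}
3^{-n}\,V_{j+1}\leq\meas[P]\leq3^n\,V_j,\qquad\theta^n\,\meas[Y]\geq2\cdot3^n\,V_j.
\end{align*}
Let $\sigma$ be given by Lemma \ref{Le:Spread}. It has $\E\,\cost(\sigma)\leq10\eta$ by b. Since $\meas[f_{s+\ell}<\lambda_j]\leq3^nV_j$, part (ii) of that lemma shows $f_{s+\ell}(\sigma_{s+\ell})\geq\lambda_j$ with probability at least $1/2$.

Let $\phi$ be the nearest point projection of $\R$ onto $[\lambda_{j+1},\lambda_j]$. As $\phi(f_s(\sigma_s))=\lambda_{j+1}$, the expected increment of $\phi(f)$ along $\sigma$ is at least $h\eta/2$. Apply Lemma \ref{Le:Segment} with $\alpha:=40/h$. Its first term is at most $h\eta/4$. Using \eqref{Eq:Theta} and Lemma \ref{Le:Spread}(i) for the second term, we find
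\begin{align*}
\frac{h\eta}{4}\leq\frac{C}{h\,V_{j+1}}\int_s^{s+\ell}\!\!\int_{\{f_t<\lambda_j\}}\Theta\d\meas\d t.
\end{align*}
Integrate this over $s\in[t'_j,t'_{j+1}]$. Each time $t$ lies in $[s,s+\ell]$ for a set of $s$ of length at most $\ell$. Thus \eqref{Eq:Energy} yields
\begin{align*}
h^3\,\eta\,V_{j+1}\leq C\ell\int_{t'_j}^{t_0}\!\!\int_{\{f_t<\lambda_j\}}\Theta\d\meas\d t\leq C\ell\,\eta\,V_j.
\end{align*}
This is \eqref{Eq:Recursion}.
\end{proof}

\subsection{One step in time}
From now on, $B$ is the closed ball of radius $4R$ about $x$, and $z_1,z_2$ are within distance $R$ of $x$. Given $T>0$, let $e^i$ be the excess function with tip $(T,z_i)$. For $0<t<T$, define
\begin{align*}
S_T(t):=\min_{q\in\mms}\big[e_t^1(q)+e_t^2(q)\big].
\end{align*}
This vanishes if and only if there are geodesics from $x$ to $z_1$ and to $z_2$ on $[0,T]$ which meet at time $t$. It is nondecreasing in $t$, since both excess functions are nondecreasing along the rays from $x$.

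\begin{proposition}[Bounded growth]\label{Pr:Step}
There are $M\geq1$ and $L\geq6$, depending only on $n$, $A$, and $\Lambda$, such that for $L\leq t_0\leq T-L$,
\begin{align*}
\min\{S_T(t_0+1),R^2/T\}\leq4M\,S_T(t_0).
\end{align*}
\end{proposition}

\begin{proof}
We choose $M\geq1$ in Step 4 and set $L:=4+2nM$. Then \eqref{Eq:Small} holds for $|t-t_0|\leq1$. It suffices to show $S_T(t_0+1)<4\eta$ whenever
\begin{align*}
M\,S_T(t_0)<\eta\leq R^2/T.
\end{align*}
Set $s:=t_0-1$, $t_1:=t_0+1$, and $b:=t_0+2$.

\textbf{Step 1. The tubes.} Let $q_0$ attain $S_T(t_0)$. Let $\gamma$ be a geodesic on $[t_0,T]$ from $q_0$ to $z_1$, and let $y:=\gamma_b$. Let $w$ be the excess function with tip $(b,y)$, and set $f:=w+Me^2$. By additivity of the cost along $\gamma$, we have $w_{t_0}(q_0)+e_b^1(y)=e^1_{t_0}(q_0)$. Therefore,
\begin{align}\label{Eq:Start}
f_{t_0}(q_0)<\eta,\qquad e_b^1(y)<\eta,\qquad e^1_t\leq w_t+\eta\quad\textnormal{for }t<b.
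\end{align}
Any point $p$ with $e^1_t(p)<5\eta$ has $u_t(p)\leq5\eta+R^2/2T$. So $\met(x,p)^2\leq11R^2$, and $p\in B$. In particular, $y\in B$ and $\{w_t<4\eta\}\subset B$.

We also need the time-reversed theory, in which $t$ is replaced by $T-t$ and $x$ by $z_1$. Let $v_t:=\met(\cdot,z_1)^2/2(T-t)$. For $t<t'$, the reversed cost from $(t',q)$ to $(t,p)$ is
\begin{align}\label{Eq:Reversed}
\begin{split}
\hat\cost(t,p;t',q)&:=v_{t'}(q)+\frac{\met(p,q)^2}{2(t'-t)}-v_t(p)\\
&\phantom{:}=\cost(t,p;t',q)+e^1_{t'}(q)-e^1_t(p).
\end{split}
\end{align}
For $b<t<T$, let $\hat w_t(q):=\hat\cost(b,y;t,q)$. This is the reversed excess function with tip $(b,y)$, and it vanishes along $\gamma$. By \eqref{Eq:Start} and \eqref{Eq:Reversed},
\begin{align}\label{Eq:Forward}
\hat w_t(q)<2\eta\quad\Longrightarrow\quad\cost(b,y;t,q)+e_t^1(q)<3\eta.
\end{align}
Hence $\{\hat w_t<2\eta\}\subset B$. Define
\begin{align*}
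P:=\{f_s<2\eta\},\qquad H:=\{w_s<4\eta\},\qquad Y:=\{\hat w_{t_0+4}<2\eta\}.
\end{align*}

\textbf{Step 2. Comparison of volumes.} We claim
\begin{align}\label{Eq:Fraction}
\meas[H]\leq C\,\meas[P].
\end{align}
Let $s\leq t\leq t_0$, $f_t(p)<2\eta$, and $q\in Y$. By \eqref{Eq:Forward},
\begin{align*}
\cost(t,p;t_0+4,q)\leq w_t(p)+\cost(b,y;t_0+4,q)<5\eta.
\end{align*}
With \eqref{Eq:Start}, Proposition \ref{Pr:DeGiorgi} applies to $f$ and gives $\meas[Y]\leq C\,\meas[P]$.

Next let $t_0+3\leq t\leq t_0+4$, $\hat w_t(q)<2\eta$, and $p\in H$. By \eqref{Eq:Reversed} and \eqref{Eq:Start},
\begin{align*}
\hat\cost(s,p;t,q)\leq\hat\cost(s,p;b,y)+\hat w_t(q)\leq w_s(p)+e^1_b(y)+\hat w_t(q)<7\eta.
\end{align*}
Moreover, $\hat w_{t_0+3}$ has a zero. Apply Proposition \ref{Pr:DeGiorgi} in reversed time to $\hat w$, with $T-t_0-3$ in the role of $t_0$, $T-s$ in the role of $r$, and target $H$. This gives $\meas[H]\leq C\,\meas[Y]$, and \eqref{Eq:Fraction} follows.

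\textbf{Step 3. A logarithmic estimate.} Write $e:=e^2$ and $\delta:=\eta/M$. We claim
\begin{align}\label{Eq:Log}
\int_s^{t_1}\!\!\int_{\{w_t<2\eta\}}\frac{|\rmd e|^2}{(e+\delta)^2}\d\meas\d t\leq\frac C\eta\,\meas[H].
\end{align}
Let $\chi:=\min\{1,(4\eta-w)_+/2\eta\}$. Test \eqref{Eq:Elliptic} for $e$ with $\chi^2/(e+\delta)$. By \eqref{Eq:Z} and \eqref{Eq:Small}, at each time $t\in[s,t_1]$,
\begin{align*}
\frac1\Lambda\int\frac{\chi^2\,|\rmd e|^2}{(e+\delta)^2}\d\meas\leq2\Lambda\int\frac{\chi\,|\rmd\chi|\,|\rmd e|}{e+\delta}\d\meas+\frac1{M\delta}\int\chi^2\d\meas.
\end{align*}
Since $M\delta=\eta$, Young's inequality gives
\begin{align*}
\int\frac{\chi^2\,|\rmd e|^2}{(e+\delta)^2}\d\meas\leq\frac C{\eta^2}\int_{\{w_t<4\eta\}}|\rmd w|^2\d\meas+\frac C\eta\,\meas[w_t<4\eta].
\end{align*}
Integrate in time and apply Lemma \ref{Le:Energy} to $w$ on $[s,t_1]$. This proves \eqref{Eq:Log}.

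\textbf{Step 4. Transport along the tube.} The set $P$ has positive measure by \eqref{Eq:Start} and \eqref{Eq:Volume}. Contract it towards $y$ as in \eqref{Eq:Contraction}, and parametrize the geodesics on $[s,b]$. Let $\sigma$ be their restriction to $[s,t_1]$. Then $\law(\sigma_t)\leq3^n\,\meas[P]^{-1}\,\meas$. By additivity of the cost, almost surely,
\begin{align*}
\cost(\sigma)<2\eta,\qquad w_t(\sigma_t)<2\eta\quad\textnormal{for }s\leq t\leq t_1.
\end{align*}
Also $e_s(\sigma_s)<2\delta$, by the definition of $P$.

Suppose $e_{t_1}(\sigma_{t_1})\geq\eta$ almost surely. Let $\phi(\xi):=\log(\delta+\min\{\xi_+,\eta\})$. Then $\phi(e)$ increases along $\sigma$ by at least $\log((M+1)/3)$. Apply Lemma \ref{Le:Segment} to $e$ with $\alpha:=\eta$. Where $\phi'(e)\neq0$, we have $e+\delta\leq2\eta$. So by \eqref{Eq:De}, the integrand in that lemma is at most $2\Lambda\eta\,|\rmd e|^2/(e+\delta)^2$. With \eqref{Eq:Log} and \eqref{Eq:Fraction}, we obtain
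\begin{align*}
\log\frac{M+1}3\leq2+\frac{C\eta}{\meas[P]}\int_s^{t_1}\!\!\int_{\{w_t<2\eta\}}\frac{|\rmd e|^2}{(e+\delta)^2}\d\meas\d t\leq C.
\end{align*}
The last constant does not depend on $M$. We now fix $M$ so large that this inequality is false.

Consequently, there is a point $q$ with $e^2_{t_1}(q)<\eta$ and $w_{t_1}(q)<2\eta$. By \eqref{Eq:Start}, it has $e^1_{t_1}(q)<3\eta$. Thus $S_T(t_1)<4\eta$.
\end{proof}

\subsection{The four-point inequality}

\begin{proof}[Proof of Theorem \ref{Th:C}]
The left-hand side of \eqref{Eq:Main} is at least $2\,S_1(s)$. Let $\bar S:=\min\{S_1,R^2\}$, a nondecreasing function on $(0,1)$. Note the scaling $S_T(Tt)=S_1(t)/T$.

Given $0<t<1$, let $h:=\min\{t,1-t\}/L$. Proposition \ref{Pr:Step} with $T:=1/h$ and $t_0:=t/h$ gives
\begin{align*}
\bar S(t+h)\leq4M\,\bar S(t).
\end{align*}
Passing from $t$ to $t+h$ multiplies $t/(1-t)$ by at least $1+1/L$. Set $\kappa:=\log(4M)/\log(1+1/L)$. Iterating, for $0<s\leq t<1$ we get
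\begin{align}\label{Eq:Iterated}
\bar S(t)\leq4M\,\Big[\frac{t\,(1-s)}{s\,(1-t)}\Big]^\kappa\,\bar S(s)\leq\frac{4M\,\bar S(s)}{[s\,(1-t)]^\kappa}.
\end{align}

We may assume $z_1\neq z_2$. Choose $t$ such that $1-t=\met(z_1,z_2)^2/8R^2$, which is at most $1/2$. For every $q\in\mms$,
\begin{align*}
e^1_t(q)+e^2_t(q)\geq\frac{\met(q,z_1)^2+\met(q,z_2)^2}{2(1-t)}-R^2\geq\frac{\met(z_1,z_2)^2}{4(1-t)}-R^2=R^2.
\end{align*}
Hence $\bar S(t)=R^2$. We conclude that
\begin{align*}
S_1(s)\geq\frac{R^2}{4M}\,\Big[\frac{s\,\met(z_1,z_2)^2}{8R^2}\Big]^\kappa.
\end{align*}
For $s\leq t$ this follows from \eqref{Eq:Iterated}, and for $s>t$ from monotonicity.
\end{proof}

\section{Applications}\label{Sec:Applications}

\subsection{Nonbranching}

\begin{proof}[Proof of Theorem \ref{Th:A}]
By Proposition \ref{Pr:Contracting}, Theorem \ref{Th:C} applies at every point and for every $R$. Let $\gamma$ and $\sigma$ be geodesics on $[0,1]$ which agree on $[0,s]$, and let $s<t\leq1$. Use \eqref{Eq:Main} with $x=\gamma_0$, $q=\gamma_s$, $z_1=\gamma_t$, $z_2=\sigma_t$, and $s/t$ in place of $s$. Its left-hand side vanishes, so $\gamma_t=\sigma_t$.
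\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:B}]
Let $x$, $q$, $z_1$, and $z_2$ be points of the limit, and let $R>\max_i\met(x,z_i)$. Approximate them by points of $M_j$. The balls of radius $8R$ about the approximations of $x$ stay within a bounded distance of $o_j$. By \eqref{Eq:Worldline} and Proposition \ref{Pr:Contracting}, the concentric balls of radius $4R$ are $(n,1)$-contracting with $n$ independent of $j$. Thus \eqref{Eq:Main} holds with uniform constants and passes to the limit. We conclude as in the previous proof.
\end{proof}

\begin{corollary}[H\"older prolongation of geodesics]\label{Cor:Holder}
In the setting of Theorem \ref{Th:C}, any two geodesics $\gamma$ and $\sigma$ on $[0,1]$ which start at $x$ and have length at most $R$ satisfy
\begin{align*}
\met(\gamma_1,\sigma_1)\leq CR\,\Big[\frac{\met(\gamma_{1/2},\sigma_{1/2})}{R}\Big]^{1/(2\kappa)}.
\end{align*}
For complete Riemannian manifolds with $\Ric\geq0$, the constants depend only on the dimension.
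\end{corollary}

\begin{proof}
Use \eqref{Eq:Main} with $z_1=\gamma_1$, $z_2=\sigma_1$, $q=\gamma_{1/2}$, and $s=1/2$. The first bracket vanishes. The second vanishes at $\sigma_{1/2}$, so at $q$ it is at most $CR\,\met(\gamma_{1/2},\sigma_{1/2})$. The last claim follows from Proposition \ref{Pr:Contracting} with $I=0$.
\end{proof}

\subsection{Consequences for optimal transport}

\begin{remark}[Removing a hypothesis]
Consider a quasi-Hilbertian $\CD(K,N)$ space, or a pointed measured Gromov--Hausdorff limit of manifolds as in Theorem \ref{Th:B} with $\Ric_N\geq K$. By the above and the stability of the $\CD$ condition \cite{lv,sturm,villani}, it is a nonbranching $\CD(K,N)$ space. All results that assume essential nonbranching therefore apply to it. For instance, $W_2$-optimal transport from an absolutely continuous measure is unique and induced by a map \cite{cm-maps}. If $\meas$ is a probability measure, the needle decomposition and the sharp L\'evy--Gromov inequality of \cite{cm-iso} hold.
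\end{remark}

\section{Examples}\label{Sec:Examples}

Both examples use branching surfaces of the kind found by Hartman \cite{hartman}. For $1<\beta<2$, endow $\T^2=(\R/2\pi\mathbf{Z})^2$ with the metric
\begin{align*}
h_\beta:=\rmd y^2+a^2\,\rmd x^2,\qquad a:=1+|\sin y|^\beta.
\end{align*}
Near the origin, $\psi:=x+\int_0^y(1-a^{-2})^{1/2}\d y'$ is a $C^1$-function with unit gradient. So short integral curves of $\nabla\psi$ are geodesics. They solve $\dot x=a^{-2}$ and $\dot y=(1-a^{-2})^{1/2}$. The last expression is asymptotic to $\sqrt2\,|y|^{\beta/2}$, and $\beta/2<1$. Hence one solution stays on $\{y=0\}$, while another follows this line up to the origin and then leaves it. Thus $h_\beta$ has arbitrarily short branching geodesics.

\subsection{Integral bounds over volumes}

\begin{example}[$L^p$-bounds do not suffice]
Replace $|\sin y|^\beta$ by $(\sin^2y+\varepsilon^2)^{\beta/2}$. The resulting metrics are smooth and converge uniformly to $h_\beta$ as $\varepsilon\to0$. Their Gauss curvatures are bounded in modulus by a fixed multiple of $|\sin y|^{\beta-2}$. They are thus bounded in $L^p$ if $p\,(2-\beta)<1$. Any finite $p$ is attained by taking $\beta$ close to $2$. So Theorem \ref{Th:B} fails if \eqref{Eq:Worldline} is replaced by an $L^p$-bound.
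\end{example}

\subsection{Infinite dimension}

\begin{proposition}[Branching without a dimension bound]
For some $K\in\R$, there is a compact $\RCD(K,\infty)$ space which is not nonbranching.
\end{proposition}

\begin{proof}
Let $h:=h_{3/2}$. For $0\leq r<1$, define metrics on $\T^2$ by
\begin{align*}
h^r:=(1-r^3)\,\big[\rmd y^2+\big(1+(\sin^2y+r^4)^{3/4}-r^3\big)^2\,\rmd x^2\big].
\end{align*}
Then $h^0=h$. For $r>0$, these metrics are smooth in all variables, $\partial_rh^r$ is negative definite, and
\begin{align}\label{Eq:Sandwich}
(1-r^3)^3\,h\leq h^r\leq h.
\end{align}
Let $r\colon[-1,1]\to[0,1)$ be even, smooth and positive on $(-1,1)$, and equal to $1-|\rho|$ for $|\rho|\geq1/2$. On $\mms:=[-1,1]\times\T^2$, consider the continuous metric $g:=\rmd\rho^2+h^{r(\rho)}$ and its length distance. This metric is smooth in the interior.

Let $V$ be a smooth, even function of $\rho\in(-1,1)$. Then
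\begin{align*}
\Hess V=V''\,\rmd\rho^2+\tfrac12\,V'\,\partial_\rho h^{r(\rho)},
\end{align*}
and $\partial_\rho h^{r(\rho)}$ is positive definite for $1/2\leq\rho<1$. If $V'$ and $V''$ grow fast enough, we therefore have $\Ric+\Hess V\geq0$ for $|\rho|\geq3/4$. By compactness of the remaining part, $\Ric+\Hess V\geq K$ in the whole interior for some $K$. The measure $\meas:=\mathrm{e}^{-V}\,\mathrm{vol}_g$ is finite and has full support.

For $1/2\leq\rho_0<1$, the domain $\{|\rho|\leq\rho_0\}$ is a compact weighted manifold with convex boundary and $\Ric+\Hess V\geq K$. Such a manifold is an $\RCD(K,\infty)$ space \cite{han}. Since $g$ is continuous on $\mms$, these domains converge to $(\mms,g,\meas)$ in the measured Gromov--Hausdorff sense as $\rho_0\to1$. The $\RCD(K,\infty)$ condition is stable under this convergence \cite{ags2}. So it holds on $\mms$.

It remains to show that short $h$-geodesics in $\{\rho=1\}$ are geodesics of $\mms$. Fix $p\in\T^2$. By \eqref{Eq:Sandwich}, the map $(\rho,p')\mapsto(1-\rho,\met_h(p,p'))$ does not increase the length of curves in $\{\rho>1/2\}$, if the target has the metric $\rmd r^2+(1-r^3)^3\,\rmd s^2$. This metric is smooth for $|r|<1/2$. The line $\{r=0\}$ solves its geodesic equation, so short pieces of it are minimizing. Hence the distance in $\mms$ between nearby points of $\{\rho=1\}$ is their $h$-distance. The branching geodesics of $h$ thus branch in $\mms$.
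\end{proof}

\end{document}
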